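\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathcal P}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Equisectional points]{Equisectional points of convex bodies and the Funk transform with two centers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no convex body in $\R^3$ has two interior points such that the plane sections through each of them have constant area. This is the analogue for sections of the equichordal point problem of 1916. The result holds for star bodies in every $\R^n$, for sections of dimension $2$ and of every sufficiently large dimension. The argument also gives a short proof of Rychlik's theorem on chords. The main tools are the Funk transform, analytic continuation of an unstable manifold, and the Schwarz--Pick lemma. No smoothness is assumed.
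\end{abstract}

\maketitle

\section{Introduction}

The Funk transform recovers the even part of a function on the sphere from its integrals over central sections. Rubin \cite{Ru} and Quellmalz \cite{Q} showed that the picture is the same when the planes pass through any other interior point: one center sees one half of the function. Agranovsky and Rubin \cite{AR} proved that two interior centers see all of it; see also \cite{A}. Their argument follows the broken line whose links pass alternately through the two centers.

In convex geometry the unknown is the surface itself, and the data are the volumes of its sections. The broken line then depends on the unknown, and the problem becomes nonlinear. Uniqueness for two interior centers is well understood \cite[Chapter 6]{G}. The present paper deals with existence, for the simplest possible data.

\vskip 0.2truecm
\noindent{\bf Setting of the Problem, Brief History, and Main Results.}
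\vskip 0.2truecm

We call $L\subset\R^n$ a {\it star body about} $p$ if
\[L=\{p+t\theta:\ \theta\in\mathbb S^{n-1},\ 0\le t\le\rho_p(\theta)\},\]
where $\rho_p$ is positive and continuous. A convex body is a star body about each of its interior points. For $1\le k<n$, the point $p$ is {\it $k$-equisectional} if all $k$-dimensional sections of $L$ through $p$ have the same volume. Bodies with one such point abound: add a small odd function to $\rho_p^k\equiv1$. Can there be two?

For $k=1$ this is the equichordal point problem of Fujiwara \cite{Fu} and of Blaschke, Rothe, and Weitzenb\"ock \cite{BRW}. A solution would have to be symmetric \cite{D} and analytic \cite{W}. Sch\"afke and Volkmer \cite{SV} excluded all but finitely many eccentricities. Their analysis shows that the obstruction is exponentially small when the two points are close. The negative answer was obtained by Rychlik \cite{Ry}, through a long study of a Riemann surface attached to the boundary curve. The question for other $k$ is the problem of two $k$-equichordal points; see \cite{G87} and \cite[Section 6.3]{G}. We know of no $k\ge2$ for which it has been answered.

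\begin{theorem}\label{main}
There is an absolute constant $k_0$ with the following property. Let $k\in\{1,2\}$ or $k\ge k_0$, let $n>k$, and let $L\subset\R^n$ be a star body about two distinct points. Then these points are not both $k$-equisectional.
\end{theorem}

The volumes prescribed at the two points need not be equal.

\begin{corollary}
In dimension three, and in all sufficiently high dimensions, a convex body has at most one interior point through which all hyperplane sections have the same volume.
\end{corollary}

The case $k=1$ is Rychlik's theorem. We include it because it costs only a few lines. The finitely many values $3\le k<k_0$ are not covered, and we do not compute $k_0$.

The proof begins with a reduction to an invariant curve of a planar map. This part follows known lines: symmetry and analyticity as in \cite{D,W,G87}, invariant manifolds as in \cite{Fa,Ry}, and an invariant integral of the kind used in \cite{V}. Passing to the complex domain is also the strategy of \cite{SV,Ry}.

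The new step for $k\le2$ is to regard the polar radius of the curve as a function of $z=\cot\theta$. We prove that it extends from infinity to the complement of the segment $[-i,i]$, with positive real part. This is done by the method of continuity, and the a priori estimate comes from the Schwarz--Pick lemma applied to consecutive vertices of the broken line. The extension vanishes at $z=\pm i$, which is incompatible with the symmetry of the body. The way we invert maps of the half-plane is borrowed from the theory of subordination in free probability \cite{B}. For large $k$ the contradiction appears much closer to the real axis, and we reach it by comparison with a Gaussian sum.

Section 2 contains the reduction and other preliminaries. Sections 3 and 4 treat $k\le2$ and $k\ge k_0$, respectively. Two technical lemmas are placed in the Appendix.

\section{Preliminaries}

\subsection{Notation}
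We write $\HH=\{z:\re z>0\}$, and $\Omega$ for the complement of $[-i,i]$ in the Riemann sphere. Let $V(z)=\sqrt{1+z^2}$ be the odd branch on $\Omega$ with $V(z)\sim z$ at infinity, and let $\kappa(z)=z/V(z)$. The formulas
\be\label{jouk}
z=\tfrac12(\zeta^{-1}-\zeta),\qquad V=\tfrac12(\zeta^{-1}+\zeta)
\ee
identify $\Omega$ with the disc $|\zeta|<1$. The set $U_t=\{|\zeta|<t\}$, $0<t<1$, is the exterior of an ellipse, whose upper vertex we denote by $iv_t$. Thus $v_t\to1$ as $t\to1$.

A holomorphic function is called real if it is real on the real axis. We denote by $\PP$ the class of even real holomorphic functions on $\Omega$ with positive real part. The symbols $O(\cdot)$ and $\lesssim$ in Section 4 and Lemma \ref{gauss} involve absolute constants.

\subsection{The Funk Transform and the Chord Map}
For a $k$-dimensional subspace $\xi$,
\[\operatorname{vol}_k(L\cap(p+\xi))=\frac1k\int_{\mathbb S^{n-1}\cap\xi}\rho_p^k(\theta)\,d_\xi\theta .\]
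The right-hand side is a Funk--Radon transform, whose kernel consists of the odd functions \cite{G,H}. Hence $p$ is $k$-equisectional if and only if
\be\label{chord}
\rho_p^k(\theta)+\rho_p^k(-\theta)=\text{const}.
\ee

For $0<a<1$ and $X=(x,y)$ in the punctured unit disc, put
\[T(X)=(1-|X|^k)^{1/k}\,\frac X{|X|}-(a,0).\]
This map has the fixed point $A=(x_a,0)$, where $x_a>0$ and $x_a^k+(x_a+a)^k=1$. Its differential at $A$ is $\operatorname{diag}(-\mu^{1-k},\mu)$ with $\mu=(x_a+a)/x_a>1$. By Lemma \ref{unst}, there is a unique analytic invariant germ $x=x_a+O(y^2)$. We call it the {\it unstable curve}.

\begin{proposition}\label{red}
Suppose that $L$ is a star body about two distinct $k$-equisectional points. Then for some $a\in(0,1)$ there is a planar star body about the origin whose boundary $\Gamma$ satisfies $T\Gamma=\Gamma$ and coincides near $A$ with the unstable curve. If $\rho(z)$ is the polar radius of $\Gamma$ at the angle $\theta\in(0,\pi)$ with $\cot\theta=z$, then for all real $z$,
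\be\label{sym}
\rho(z)^k+\rho(-z)^k=1,
\ee
\be\label{realeq}
w=z+\frac{a\sqrt{1+z^2}}{\rho(z)}\quad\Longrightarrow\quad z=w-\frac{a\sqrt{1+w^2}}{\rho(-w)}.
\ee
\end{proposition}

\begin{proof}
Intersecting $L$ with a $2$-plane through the two points $p_\pm$, we may assume that $L$ is planar and that (\ref{chord}) holds at $p_\pm$ with constants $C_\pm$. Place $p_\pm$ on the $x$-axis so that $p_+-p_-=(a,0)$, $a>0$. Put
\[\Gamma_\pm=\pm(\partial L-p_\pm),\qquad T_\pm(X)=(C_\pm-|X|^k)^{1/k}\frac X{|X|}-(a,0).\]
Then $T_\pm$ is a homeomorphism of $\Gamma_\pm$ onto $\Gamma_\mp$ preserving the sign of $y$. Let $A_\pm=(x_\pm,0)$ be the point of $\Gamma_\pm$ on the positive $x$-axis. We have $T_\pm A_\pm=A_\mp$ and
\be\label{axis}
x_\pm^k+(x_\mp+a)^k=C_\pm .
\ee
If $T_\pm(x,y)=(x',y')$, then
\be\label{slope}
x/y=x'/y'+a/y'.
\ee
Since $y'$ is bounded, the backward orbit of any point of $\Gamma_\pm$ with $y\ne0$ under $T_\mp T_\pm$ converges to $A_\pm$. The differential of $T_\mp T_\pm$ at $A_\pm$ is $\operatorname{diag}(\lambda^{1-k},\lambda)$, where $\lambda=(x_++a)(x_-+a)/(x_+x_-)>1$. If $k=1$, then $C_+=C_-$ by (\ref{axis}), and this map fixes the $x$-axis pointwise near $A_\pm$. By Lemma \ref{unst}, $\Gamma_\pm$ coincides near $A_\pm$ with an even analytic graph $x=x_\pm+O(y^2)$.

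Remove from $\partial L$ the two short arcs, around the ends of the axial chord, on which $|y|<1/Z$. On each remaining arc the functions $z_\pm=(x-x(p_\pm))/y$ are monotone. Orient the arcs so that they increase, and put $I_\pm=\int|y|^k\,dz_\pm$. Since $z_--z_+=a/y$ and each arc begins and ends at the same height, $I_+=I_-$.

Two points with the same $z_\pm=z$ are the ends of a chord through $p_\pm$, so their values of $|y|^k$ add up to $C_\pm(1+z^2)^{-k/2}$. Near an end of the axial chord at distance $d$ from $p_\pm$, we have $|y|=d|z|^{-1}(1+O(z^{-2}))$. Therefore, as $Z\to\infty$,
\[I_\pm=C_\pm\int_{-Z}^Z\frac{dz}{(1+z^2)^{k/2}}+2\sum_{d=x_\pm,\ x_\mp+a}\ \int_Z^{dZ}\frac{d^k}{z^k}\,dz+o(1).\]
For $k>1$ the sum tends to zero, so $C_+=C_-$. By (\ref{axis}), the strictly increasing function $(t+a)^k-t^k$ takes the same value at $x_+$ and $x_-$. For $k=1$ the terms of the sum are $d\log d$, and the same conclusion holds for the strictly increasing function $(t+a)\log(t+a)-t\log t$. Thus $C_+=C_-$ and $x_+=x_-$ in all cases.

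After a dilation, $C_\pm=1$, $a<1$, and $T_\pm=T$. By the uniqueness in Lemma \ref{unst}, both $\Gamma_\pm$ coincide near $A$ with the unstable curve of $T$. Iterating $T^2$, we see that $\Gamma_+=\Gamma_-$ and that this curve is symmetric in the $x$-axis. Now (\ref{sym}) follows from (\ref{chord}), and (\ref{realeq}) from (\ref{slope}).
\end{proof}

For every $a\in(0,1)$, the quotient $z=x/y$ is a local parameter on the unstable curve, with $z=\infty$ at $A$. The polar radius $r(z)=yV(z)$ and the function $s=(1-r^k)^{1/k}$ are even, real, and holomorphic near $\infty$, and $s(\infty)=x_a+a$. Put
\be\label{defs}
G=\frac{aV}r,\quad B=\frac{aV}s,\quad F(z)=z+G(z),\quad \Psi(w)=w-B(w).
\ee
Invariance of the curve is equivalent to
\be\label{fe}
G=B\circ F,\qquad\text{that is,}\qquad \Psi\circ F=\mathrm{id}.
\ee
If $w=F(z)$, then $y=r(z)/V(z)=s(w)/V(w)$ and $wy=zy+a$. This gives the laws of cosines
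\be\label{cos1}
s(w)\kappa(w)=r(z)\kappa(z)+a,\qquad s(w)^2=r(z)^2+2ar(z)\kappa(z)+a^2,
\ee
\be\label{cos2}
r(z)^2=s(w)^2-2as(w)\kappa(w)+a^2 .
\ee

\subsection{Functions with Positive Real Part}
By the Schwarz--Pick lemma, holomorphic maps $\HH\to\HH$ do not increase the quantity
\[\delta(z,w)=\frac{|z-w|^2}{\re z\,\re w}.\]

\begin{lemma}\label{herg}
If $f\in\PP$, then there is a finite measure $\nu\ge0$ on $[-1,1]$ such that
\be\label{rep}
V(z)f(z)=f(\infty)z+\int\frac{d\nu(u)}{z-iu}.
\ee
In particular, $Vf$ maps $\HH$ into $\HH$. If $\re f\ge c>0$, then on $\HH$,
\be\label{low}
\frac{\re\,(Vf)}{\re z}\ge f(\infty)+\frac{2c|\zeta|^2}{1-|\zeta|^2}.
\ee
\end{lemma}

\begin{proof}
By the Herglotz formula in the variable $\zeta^2$, the function $f$ is a positive mixture of the kernels
\[\frac{1-\zeta^4}{1-2\zeta^2\cos t+\zeta^4}=\frac{zV}{z^2+u^2},\qquad u=\sin\frac t2 .\]
Multiplied by $V$, such a kernel becomes $z+(1-u^2)z/(z^2+u^2)$. This gives (\ref{rep}). To get (\ref{low}), apply the same formula to $f-c$ and note that $\re V/\re z=(1+|\zeta|^2)/(1-|\zeta|^2)$ by (\ref{jouk}).
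\end{proof}

\section{Chords and Plane Sections via the Schwarz--Pick Lemma}

Throughout this section $k\in\{1,2\}$. We call $a\in(0,1)$ {\it regular} if the germs $r$ and $s$ extend to functions in $\PP$. Our first aim is the following statement.

\begin{theorem}\label{reg}
Every $a\in(0,1)$ is regular.
\end{theorem}

\subsection{A Priori Estimates}
In this subsection $a$ is regular. By Lemma \ref{herg}, $G$, $B$, and $F$ map $\HH$ into $\HH$. Moreover, $F$ is odd and maps the ray $(i,i\infty)$ into itself. Thus $F(\Omega)\subset\Omega$, and (\ref{fe})--(\ref{cos2}) hold on $\Omega$. Let $\nu$ be the measure in (\ref{rep}) for $B$, and put
\be\label{K}
K(w)=\frac{\re B(w)}{\re w}=\beta+\int\frac{d\nu(u)}{|w-iu|^2},\qquad \beta=\frac a{x_a+a}<1 .
\ee
Then $\re\Psi(w)=(1-K(w))\re w$, and
\be\label{D}
D:=F(\HH)=\{w\in\HH:\ K(w)<1\}.
\ee
Indeed, if $w\in\HH$ and $z=\Psi(w)\in\HH$, then both $w$ and $F(z)$ are fixed by the self-map $z+B$ of $\HH$. This map is not the identity, so $w=F(z)$.

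The next lemma is the heart of the proof.

\begin{lemma}\label{key}
The function $s$ cannot have a finite limit with zero real part along a sequence in $\HH$ that converges to a point $iu$, $-1<u<1$.
\end{lemma}

\begin{proof}
Suppose it has. Since $r^k+s^k=1$ and $\re r>0$, the function $r$ tends to a limit $r_0$, where $\re r_0=1$ if $k=1$, and $r_0\in[1,\infty)$ if $k=2$. Along the same sequence,
\[\kappa\to i\tau=\frac{iu}{\sqrt{1-u^2}},\qquad G\to g=\frac{a\sqrt{1-u^2}}{r_0},\qquad F\to z_1=iu+g .\]
Here $z_1\in\HH$. Put $z_2=F(z_1)$, $r_j=r(z_j)$, and $s_j=s(z_j)$. By (\ref{fe}) and (\ref{cos1}),
\be\label{first}
B(z_1)=g,\quad s_1\kappa(z_1)=a+i\tau r_0,\quad s_1^2=r_0^2+2ia\tau r_0+a^2 .
\ee

Let $k=1$. Then $s_1^2=(r_0+ia\tau)^2+a^2(1+\tau^2)$. The quantity $2(\re\sqrt q)^2=|q|+\re q$ does not decrease when a positive number is added to $q$. Hence $\re s_1\ge1$, which contradicts $\re r_1>0$.

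Let $k=2$, so that $g>0$. The function $s/r$ has positive real part. Otherwise it would be purely imaginary somewhere, and there $r^2$ and $s^2$ would be real and of opposite signs. Put $\omega=s_1/r_1$ and $p=\re\omega$. Then $B(z_2)=G(z_1)=g\omega$ and $z_2=iu+g(1+\omega)$, so that
\be\label{dist}
\delta(z_1,z_2)=\frac{|\omega|^2}{1+p}.
\ee
The Schwarz--Pick lemma for $B$ gives $|\omega-1|^2/p\le|\omega|^2/(1+p)$, that is,
\[|\omega|^2\le 2p^2+p-1 .\]
On the other hand, by (\ref{first}),
\be\label{r1}
r_1^2=-(r_0^2-1)-a^2-2ia\tau r_0
\ee
has negative real part. Therefore $\omega^2=r_1^{-2}-1$ has real part less than $-1$, which means $|\omega|^2>2p^2+1$. The two inequalities yield
\[p>2,\qquad|\omega|>3,\qquad|r_1^2|=|1+\omega^2|^{-1}<1/8 .\]
By (\ref{cos1}) and (\ref{first}),
\[s_2^2=(r_1^2+a^2)+2(a^2+ia\tau r_0)/\omega .\]
By (\ref{r1}), both expressions in parentheses have modulus at most $|r_1^2|$. Hence $|s_2^2|<5/24$, and $\omega_2=s_2/r_2$ satisfies $|\omega_2|<\sqrt{5/19}<0.6$. It follows that
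\[\delta(\omega,\omega_2)\ge\frac{(0.8\,|\omega|)^2}{0.6\,p}>\frac{|\omega|^2}{1+p}.\]
In view of (\ref{dist}), this contradicts the Schwarz--Pick lemma for $s/r$.
\end{proof}

\begin{lemma}\label{comp}
The closure of $D$ in the Riemann sphere lies in $\Omega$. The functions $r$ and $s$ are bounded, $r(z)\to0$ as $z\to\pm i$, and $\inf_\Omega\re s>0$.
\end{lemma}

\begin{proof}
Suppose that $D$ accumulates at $w_*\in[-i,i]$. By (\ref{K}), (\ref{D}), and Fatou's lemma, $\int|w_*-iu|^{-2}d\nu(u)<\infty$. By dominated convergence,
\[B(w)=B_*+(b+o(1))(w-w_*),\qquad \re B_*=0,\quad b>0,\]
as $w\to w_*$ nontangentially in $\HH$. There are three cases.

(i) $B_*=0$. Then $s=aV/B\to\infty$, so $(B/G)^k=s^{-k}-1\to-1$. Thus $G/B$ has a nontangential limit equal to $-1$ or $\pm i$. Along one of the rays $\arg(w-w_*)=\pm\pi/4$, the function $G$ then leaves $\HH$, which is impossible.

(ii) $B_*\ne0$ and $w_*=\pm i$. Let $w\to w_*$ horizontally. Then $s\to0$, $r\to1$, and $G(w)\sim aV(w)\to0$. Hence $F(w)\to w_*$ at the angle $\pm\pi/4$. But then $G(w)=B(F(w))\to B_*\neq0$.

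(iii) $B_*\ne0$ and $w_*\ne\pm i$. Then $s$ has a finite imaginary limit, contrary to Lemma \ref{key}.

Thus $\overline D\subset\Omega$. By (\ref{cos2}), $r$ is bounded, and so is $s$. Since $|G|\ge\min_{\overline D}|B|>0$, we have $r=aV/G\to0$ and $s\to1$ at $\pm i$. The last assertion now follows from Lemma \ref{key}.
\end{proof}

In particular, $\nu\ne0$. Hence, by (\ref{K}),
\be\label{mono}
\frac{\partial K}{\partial(\re w)}<0\quad\text{on }\HH .
\ee

\subsection{The Method of Continuity}
The following lemma performs one step of the continuation.

\begin{lemma}\label{step}
Let $\sigma$ be even, real, holomorphic, and zero-free near $\overline U_t$, with $\sigma(\infty)>a$. Put $B=aV/\sigma$ and $\Psi=\mathrm{id}-B$, and extend $K=\re B/\re w$ to $\overline U_t$ by continuity. Suppose that
\be\label{cond}
K>0\ \text{ on }\overline U_t,\qquad K>1\ \text{ on }\partial U_t,\qquad \im\Psi(iv_t)<1 .
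\ee
Then the inverse of $\Psi$ at $\infty$ extends to a holomorphic map $F:\Omega\to U_t$ with $F(\HH)\subset\HH$ and $K\circ F\le1$. The function $\tilde r=aV/(B\circ F)$ belongs to $\PP$, and
\be\label{cos3}
\tilde r(z)^2=\sigma(w)^2-2a\sigma(w)\kappa(w)+a^2,\qquad w=F(z).
\ee
\end{lemma}

\begin{proof}
Let $D'=\{w\in U_t\cap\HH:K(w)<1\}$. At every finite boundary point of $D'$ we have $\re\Psi=0$. The only pole of $\Psi$ is a simple one at $\infty$, with positive leading coefficient. Hence $\Psi:D'\to\HH$ is proper of degree one. Let $F$ be its inverse.

Fix $u>1$. By (\ref{cond}), the function $\im\Psi(iv)-u$ changes sign from negative to positive at some $v>v_t$. This zero is simple, because at a zero of order at least three the point $iu+\varepsilon$ would have two preimages in $D'$. The local inverse of $\Psi$ at $iv$ therefore continues $F$ across $iu$, with imaginary values on the imaginary axis. By reflection, $F$ extends to an odd real map $\Omega\to U_t$.

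Formula (\ref{cos3}) is derived in the same way as (\ref{cos2}), and it shows that $\tilde r$ is bounded. When $z\in\HH$ approaches $[-i,i]$, the limit values of $V(z)$ are nonnegative, while $1/B(F(z))$ is bounded and has positive real part. Since $\tilde r$ is even and $\tilde r(\infty)=\sigma(\infty)-a>0$, the maximum principle gives $\re\tilde r>0$.
\end{proof}

Conditions (\ref{cond}) persist under small changes of $a$, and of $\sigma$ in a neighborhood of $\overline U_t$. If $\sigma\in\PP$ and $\re(1/\sigma)\ge c>0$, they hold for all $t$ close to $1$, with a threshold depending only on $ac$. This follows from (\ref{low}) and from the inequality $\im\Psi(iv)\le v-ac\sqrt{v^2-1}$.

\begin{proof}[Proof of Theorem \ref{reg}]
We show that the set of regular values is nonempty, closed, and open in $(0,1)$. A subscript $a$ indicates dependence on the parameter. By Lemma \ref{unst}, the germs $r_a$ and $s_a$ depend continuously on $a$ in a locally uniform neighborhood of $\infty$.

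{\bf 1.} Let $a$ be close to $1$, and consider the compact convex set
\[\mathcal K=\{\sigma\in\PP:\ |\sigma-1|\le1/2,\ \sigma(\infty)=x_a+a\}\]
with the topology of locally uniform convergence. Lemma \ref{step} applies to every $\sigma\in\mathcal K$. Since $a<x_a+a<1$, the inequalities $K\circ F\le1$ and (\ref{low}) show that $F(\Omega)$ shrinks to $\infty$ as $a\to1$, uniformly in $\sigma$. By (\ref{cos3}), $\tilde r\to0$ uniformly. Also $\tilde r(\infty)=x_a$. Thus $\sigma\mapsto(1-\tilde r^k)^{1/k}$ maps $\mathcal K$ into itself. This map is continuous by Montel's theorem, because $F$ is determined by its germ at $\infty$. The Schauder--Tychonoff theorem provides a fixed point. It solves (\ref{fe}), so it describes the unstable curve by the uniqueness in Lemma \ref{unst}. Hence $a$ is regular.

{\bf 2.} Functions in $\PP$ whose values at $\infty$ lie in a compact subset of $(0,\infty)$ form a compact family. Hence the set of regular values is closed.

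{\bf 3.} Let $a_0$ be regular; symbols without subscripts refer to $a_0$. By Lemma \ref{comp} and the Schwarz lemma, $F(U_t)\subset U_{\gamma t}$ for some $\gamma<1$ and all $t$. Suppose that $s_a$ extends to $U_t$ and converges there to $s$ as $a\to a_0$. The map $\Psi$ is injective on $F(\Omega)$. By Rouch\'e's theorem, for any $t'<\min(1,t/\gamma)$ the inverse $F_a$ of $\Psi_a$ extends to $U_{t'}$ and converges to $F$. Then $r_a=aV/(B_a\circ F_a)$ and $s_a=(1-r_a^k)^{1/k}$ extend to $U_{t'}$ and converge as well. After finitely many steps this holds on any prescribed $U_t$.

By Lemma \ref{comp}, $s$ satisfies (\ref{cond}) for some $t$, and so does $s_a$ for $a$ near $a_0$. By Lemma \ref{step}, $r_a$ extends to a function in $\PP$. To conclude that $s_a\in\PP$, it remains to show that $r_a$ omits the set $E$, where $E=\{\re z\ge1\}$ if $k=1$ and $E=[1,\infty)$ if $k=2$.

Otherwise $r_{a_j}(z_j)\in E$ for some $a_j\to a_0$ and some $z_j$ with $\re z_j\ge0$. A subsequence of $F_{a_j}(z_j)$ converges to a point $w\in\overline U_t\cap\overline\HH$ with $K(w)\le1$. By (\ref{D}) and (\ref{mono}), $w\in\overline D$. Comparing (\ref{cos3}) with (\ref{cos2}), we find that $E$ meets the closure of $r(\Omega)$. This contradicts $\inf\re s>0$.
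\end{proof}

\subsection{Proof of Theorem \ref{main} for $k\le2$}
Suppose that the curve $\Gamma$ of Proposition \ref{red} exists, and let $w(z)$ be the real map in (\ref{realeq}). We have $\rho=r$ for large positive $z$. If $z>0$ and $\rho=r$ at $w(z)$, then $\Psi(w(z))=z$ by (\ref{sym}) and (\ref{realeq}). By (\ref{D}), $w(z)=F(z)$, so $\rho=r$ at $z$. Since the iterates of $w$ tend to $+\infty$, we get $\rho=r$ on $(0,\infty)$.

By (\ref{mono}), $\re\Psi'>0$ at every point of $\HH$ where $\re\Psi=0$. By (\ref{D}), the local inverse of $\Psi$ at such a point continues $F$ across the imaginary axis. This applies to $w(0)>0$. As $\Psi(w(z))=z$ for all real $z$ near $0$, the continuation of $F$ agrees with $w(z)$ on both sides of $0$. Hence $r|_{\HH}$ extends holomorphically across $0$ and equals $\rho$ on the real axis there. Now (\ref{sym}) yields
\be\label{half}
\re\,r(iu)^k=1/2
\ee
for small real $u$.

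Let $u_*\le1$ be the largest number such that $r|_{\HH}$ extends holomorphically across $\{iu:0\le u<u_*\}$. Then (\ref{half}) holds for $0\le u<u_*$. Since $\re r\ge0$, it implies $\re r(iu)\ge1/2$.

Suppose that $u_*<1$. As $r$ is bounded, $F(iu)=iu+a\sqrt{1-u^2}/r(iu)$ has a limit point $w_*\in\HH$ as $u\to u_*$, and $\Psi(w_*)=iu_*$. The local inverse of $\Psi$ at $w_*$ extends $F$, and with it $r$, across $iu_*$. This contradicts the choice of $u_*$. Hence $u_*=1$. But $r(iu)\to0$ as $u\to1$ by Lemma \ref{comp}, contrary to (\ref{half}). \qed

\section{Sections of Large Dimension via Gaussian Sums}

Now let $k$ be large, and suppose that the curve $\Gamma$ of Proposition \ref{red} exists. Taking $z=0$ in (\ref{sym}) and (\ref{realeq}), we get $2^{-2/k}+a^2=\rho(-w)^2<1$. Hence
\[a^2<2/k .\]
We shall continue the polar radius of $\Gamma$, as a function of $c=a\cos\theta$, to the rectangle
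\[\Pi=\{c:\ |\re c|<a^2/10,\ |\im c|<6/k\}.\]

\subsection{Complex Orbits}
Let $\mathcal B$ be the open ball of radius $\log k$ in $\ell^\infty$. Given $c_0\in\Pi$ and $g=(g_m)_{m\ge1}\in\mathcal B$, put $s_m=e^{g_m/k}$ and define, for $m\ge0$,
\begin{align*}
Q_m&=a^2-c_m^2,& r_m&=\sqrt{s_{m+1}^2-Q_m}-c_m,\\
c_{m+1}&=\frac{r_mc_m+a^2}{s_{m+1}},& L_m&=k\log\frac{s_{m+1}}{r_m}.
\end{align*}
All branches are principal. From $s_{m+1}^2=r_m^2+2r_mc_m+a^2$ one obtains
\be\label{apm}
\frac{a\pm c_{m+1}}{a\pm c_m}=\frac{r_m}{s_{m+1}}\left(\frac{r_m+s_{m+1}+a}{r_m+s_{m+1}-a}\right)^{\pm1},\qquad \frac{Q_{m+1}}{Q_m}=e^{-2L_m/k}.
\ee
Since $|a\pm c_m|\ge|\im c_m|$, we also have
\be\label{imc}
|\im c_m|\le|Q_m|^{1/2}.
\ee

As long as $|Q_m|\le3/k$, we have $c_m=O(k^{-1/2})$ and $r_m=1+O(k^{-1/2})$, and
\be\label{inc}
\begin{aligned}
c_{m+1}-c_m&=Q_m\,(1+O(k^{-1/2})),\\
L_m&=k\,\ell(c_m)+O\big((|c_m|+|Q_m|)\log k\big).
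\end{aligned}
\ee
Here $\ell(c)=-\log(\sqrt{1-a^2+c^2}-c)$. In the relevant range $\ell'=1+O(1/k)$, $\ell$ is real on the real axis, and $\re\ell\ge0$ on the imaginary axis.

\begin{lemma}\label{orb}
For all $m\ge1$,
\[|Q_m|\le3/k,\qquad \re c_m\ge\tfrac34|Q_m| .\]
Moreover, $c_m\to a$ uniformly in $c_0$ and $g$.
\end{lemma}

\begin{proof}
We use induction. Clearly $|Q_0|,|Q_1|\le3/k$. Put $t_m=\log|(a+c_m)/(a-c_m)|$, so that
\[\frac{\re c_m}{|Q_m|}=\frac{\sinh t_m}{2a}.\]
This quotient exceeds $-1/9$ for $m=0$. By (\ref{apm}), $t_{m+1}-t_m=2a(1+O(k^{-1/2}))$, so the quotient grows by at least $0.9$ at each step. This gives the second inequality.

If $|Q_m|\le1/k$, then $|Q_{m+1}|\le3/k$. If $|Q_m|>1/k$ and $m\ge1$, then (\ref{imc}) and (\ref{inc}) give
\[\re L_m\ge\tfrac k4|Q_m|-O(|Q_m|^{1/2}\log k)>0,\]
so that $|Q_{m+1}|<|Q_m|$. This completes the induction. Finally, $t_m\to\infty$ uniformly.
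\end{proof}

By (\ref{inc}), $\re L_m\ge ka/2$ for all large $m$, uniformly in $c_0$ and $g$. Therefore the series
\[f_m=1-e^{-L_m}+e^{-L_m-L_{m+1}}-\cdots\]
define a bounded sequence, holomorphic in $(c_0,g)$, and
\be\label{rec}
f_m=1-e^{-L_m}f_{m+1}.
\ee

\begin{lemma}\label{est}
If $k$ is large, then $|\arg f_m|\le2$ and $1/3\le|f_m|\lesssim\sqrt k$ for all $m\ge1$.
\end{lemma}

\begin{proof}
Fix $m$, and set
\[k\,\ell(c_m)=P+i\psi,\quad H=k|Q_m|,\quad \eta=P+\sqrt H,\quad J=\lceil k^{1/10}/\eta\rceil .\]
We have $P\ge(k-O(1))\re c_m\ge0.7H$. Hence $\re c_m\lesssim\eta/k$ and $|c_m|\lesssim\eta k^{-1/2}$. Since $\im Q_m=-2\re c_m\im c_m$ and $\re Q_m\ge-(\re c_m)^2$, we get
\[|kQ_m-H|\lesssim\eta^2k^{-1/2}.\]
For $0\le j<J$ we have $j\eta\le k^{1/10}$. Induction based on (\ref{apm}), (\ref{inc}), and $|L_{m+j}|\lesssim k|c_{m+j}|$ gives
\[|c_{m+j}|\lesssim\eta k^{-1/2},\qquad Q_{m+j}=Q_m(1+O(k^{-2/5})).\]
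Consequently,
\[L_{m+j}=P+i\psi+jH+\varepsilon_j,\qquad|\varepsilon_j|\lesssim j\eta^2k^{-2/5}+|c_{m+j}|\log k .\]
Using $c_m=O(k^{-1/2})$ for the term $j=0$, we obtain
\be\label{err}
\sum_{j<J}|\varepsilon_j|\lesssim k^{-1/5}.
\ee

Let $x_j$, $\varphi_j$, and $M$ be as in Lemma \ref{gauss}. Then $M\lesssim\sqrt k$. Indeed, $M\lesssim1$ if $|\psi|\le1$. If $|\psi|>1$, then $|\im c_m|\gtrsim1/k$, and $\eta\gtrsim k^{-1/2}$ by (\ref{imc}). By (\ref{rec}),
\[f_{m+j}-\varphi_j=-e^{-L_{m+j}}(f_{m+j+1}-\varphi_{j+1})-(e^{-L_{m+j}}-x_j)\varphi_{j+1}.\]
Iterate this identity $J$ times and put $S=\sup_{m\ge1}|f_m|<\infty$. By (\ref{err}) and Lemma \ref{gauss},
\[|f_m-\varphi_0|\lesssim k^{-1/5}M+\exp(-2k^{1/10}/7)\,S .\]
Taking the supremum over $m$ gives $S\lesssim\sqrt k$. Hence $f_m=\varphi_0(1+O(k^{-1/5}))$, and the lemma follows because $\re\varphi_0\ge1/2$.
\end{proof}

\subsection{Proof of Theorem \ref{main} for $k\ge k_0$}
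We use the Earle--Hamilton theorem \cite{EH}. It states that if a holomorphic map sends a bounded domain in a Banach space into a subset at positive distance from the complement, then its iterates converge to its unique fixed point.

By Lemma \ref{est}, the map $g\mapsto(\log f_m)_{m\ge1}$ sends $\mathcal B$ into $\frac23\mathcal B$. Hence it has a unique fixed point. As a bounded limit of the iterates of $0$, this point is holomorphic in $c_0\in\Pi$ and real for real $c_0$. At the fixed point $s_m^k=f_m$, so (\ref{rec}) becomes $r_m^k+s_m^k=1$ for $m\ge1$.

Let $c_0$ be real. By (\ref{apm}), $c_m=a\cos\theta_m$ with $0<\theta_m<\pi$. The points $X_m=r_m(\cos\theta_m,\sin\theta_m)$ satisfy $TX_{m+1}=X_m$, and $\theta_m\to0$. The upper and lower limits $r^*,r_*$ of $r_m$ therefore satisfy
\[(r^*+a)^k+(r_*)^k=1=(r_*+a)^k+(r^*)^k .\]
Since $(t+a)^k-t^k$ is strictly increasing, $r^*=r_*=x_a$. Thus $X_m\to A$. By Lemma \ref{unst}, $X_m\in\Gamma$ for large $m$, and hence $X_0\in\Gamma$.

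So $r_0=r_0(c_0)$ is a holomorphic extension of the polar radius of $\Gamma$ to $\Pi$. By (\ref{sym}), $\re\,r_0(i\tau)^k=1/2$ for $0\le\tau\le5/k$. On the other hand, $r_0^k=e^{-L_0}f_1$. By (\ref{inc}) and Lemma \ref{est}, this function has the continuous argument $-k\tau+\arg f_1+o(1)$, which vanishes at $\tau=0$ and is less than $-\pi/2$ at $\tau=5/k$. This is a contradiction. \qed

\section{Appendix}

The first lemma is a form of Poincar\'e's classical theorem on unstable manifolds. We include the proof because of the neutral case $k=1$.

\begin{lemma}\label{unst}
Let $S$ be a real analytic map near a fixed point $A=(x_*,0)$, commuting with $(x,y)\mapsto(x,-y)$. Suppose that $DS(A)=\operatorname{diag}(\lambda,\mu)$ with $|\lambda|\le1<\mu$. Then there is a unique invariant analytic germ $x=\phi(y)$ through $A$. The function $\phi$ is even and real, and depends continuously on analytic parameters. If $|\lambda|<1$, or if $S$ fixes the $x$-axis pointwise, then every backward orbit converging to $A$ eventually lies on this germ.
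\end{lemma}

\begin{proof}
Consider holomorphic maps $\Phi(t)=A+(0,t)+O(t^2)$ on a small disc, with the metric $\sup|\Phi_1-\Phi_2|/|t|^2$. On a suitable ball, the operator $\Phi\mapsto S(\Phi(\cdot/\mu))$ is a contraction with constant close to $1/\mu$, locally uniformly in the parameters. Its fixed point parametrizes the required germ.

Put $d=x-\phi(y)$. Then $d\circ S=Nd$, where $N$ is holomorphic and $N(A)=\lambda$. Along a backward orbit $X_j=(x_j,y_j)\to A$, the $y_j$ decay geometrically, and
\[d(X_0)=d(X_j)\,N(X_1)\cdots N(X_j).\]
The products are bounded if $|\lambda|<1$. They are also bounded if $S$ fixes the $x$-axis, since then $N=1+O(y)$. In both cases $d(X_0)=0$. For uniqueness, note that $d/y$ is bounded on any other invariant graph through $A$, and that $S$ multiplies $d/y$ by a factor close to $\lambda/\mu$. Hence $d=0$ on that graph.
\end{proof}

\begin{lemma}\label{gauss}
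Let $H>0$, $P\ge0.7H$, $\psi\in\R$, and $\eta=P+\sqrt H$. Put
\[x_j=e^{-P-i\psi-jH},\qquad \varphi_j=1-x_j+x_jx_{j+1}-\cdots,\]
and $M=\min(1+1/\eta,\ |1+e^{-i\psi}|^{-1})$. Then
\[|x_0\cdots x_{j-1}|\le2e^{-2\eta j/7},\qquad\re\varphi_0\ge\tfrac12,\qquad\sup_j|\varphi_j|\lesssim M\lesssim|\varphi_0| .\]
\end{lemma}

\begin{proof}
Write $-e^{-i\psi}=e^{i\gamma}$ with $|\gamma|\le\pi$. Then $\varphi_0=\sum_{j\ge0}b_je^{ij\gamma}$, where
\[b_j=|x_0\cdots x_{j-1}|=e^{-(P-H/2)j}\,e^{-Hj^2/2}.\]
The first inequality follows from $P-H/2\ge2P/7$ and $Hj^2\ge2j\sqrt H-1$. The sequence $(b_{|j|})_{j\in\mathbb Z}$ is a product of two positive definite sequences, so $2\re\varphi_0-1\ge0$. The bound $|\varphi_j|\lesssim M$ follows from the triangle inequality and summation by parts.

It remains to prove that $M\lesssim|\varphi_0|$. This is clear for $\eta\ge1$, so let $\eta<1$. Then $b_j\gtrsim1$ for $j\le3/\eta$. If $|\gamma|\le\varepsilon\eta$, with a small absolute constant $\varepsilon$, then
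\[|\varphi_0|\ge\sum b_j-|\gamma|\sum jb_j\gtrsim1/\eta .\]
If $|\gamma|>\varepsilon\eta$, we use the identity behind the Enestr\"om--Kakeya theorem,
\[\re\,[(1-e^{i\gamma})\varphi_0]=\sum_{j\ge0}(b_j-b_{j+1})\big(1-\cos(j+1)\gamma\big).\]
All terms are nonnegative. For $1/\eta\le j\le3/\eta$ we have $b_j-b_{j+1}\gtrsim\eta$. This block contains $q\ge2$ consecutive integers, with $q\gtrsim1/\eta$, and the mean of $1-\cos(j+1)\gamma$ over it is at least
\[1-\frac{|\sin(q\gamma/2)|}{q\,|\sin(\gamma/2)|}\gtrsim1 .\]
Hence $|\varphi_0|\gtrsim|1-e^{i\gamma}|^{-1}\ge M$.
\end{proof}

\end{document}
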